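\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{titlesec}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\titleformat{\section}[hang]{\scshape\large\bfseries\filcenter}{\S\thesection}{4pt}{}
\titleformat{\subsection}[hang]{\scshape\bfseries}{\thesubsection.}{4pt}{}

\newcommand{\ex}{\mathop{\mathbb{E}}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\ZN}{\mathbb{Z}_N}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\HK}{\mathrm{HK}}

\begin{document}
\begin{center}\Large{\bfseries\scshape Approximate varieties in cyclic groups}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
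\end{center}

\begin{quote}\footnotesize
\centerline{\textbf{Abstract}}
A subset of $\mathbb{Z}/N\mathbb{Z}$ with many additive quadruples has a large intersection with a generalized arithmetic progression of comparable size, and the constants do not depend on its density. Gowers proposed a quadratic analogue of this form of Freiman's theorem, and Mili\'cevi\'c proved it in vector spaces over a fixed odd prime field.

We prove such a theorem in cyclic groups of prime order, and in every degree. Suppose that $V$ has density $\delta$, that $\|\id_V-\delta\|_{\mathsf{U}^k}\leq (c\delta/2)^{D}$ with $D$ depending only on $k$, and that $V$ contains at least $c\delta^{2^{k+1}-1}N^{k+2}$ additive cubes of dimension $k+1$. Then $V$ is commensurable with the zero set of a nil-polynomial of degree $k$ on a nil-Bohr cell. The complexity and the commensurability constants depend only on $k$ and $c$. The main ingredient is a higher order Balog--Szemer\'edi--Gowers theorem with polynomial bounds, whose proof uses no inverse theorem.
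\end{quote}

\section{Introduction}

The study of approximate algebraic structures began with Freiman's description of sets of integers with small sumset. Together with the Balog--Szemer\'edi--Gowers theorem, it gives the following statement. Throughout, $\ZN$ is a cyclic group of prime order.

\begin{theorem}[see~\cite{Gowers,GreenRuzsa}]\label{linear}
If $V\subseteq\ZN$ contains at least $c|V|^3$ solutions of $x+y=z+w$, then there is a generalized arithmetic progression $P$ of rank $O_c(1)$ such that $|P|=O_c(|V|)$ and $|P\cap V|=\Omega_c(|V|)$.
\end{theorem}

Two relatives of this theorem have been extended to all degrees. Approximate homomorphisms generalize to approximate polynomials, which Manners~\cite{MannersApprox} described in $\ZN$. Functions with large $\mathsf{U}^2$ norm generalize to functions with large $\mathsf{U}^{k+1}$ norm, which were described by Green, Tao and Ziegler~\cite{GTZ}. In finite vector spaces the quantitative theory is now very strong~\cite{GM,MilUk,GreenPeluse}. This paper concerns the higher order version of Theorem~\ref{linear} itself; see Table~\ref{table}.

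\begin{table}[h]\centering
\begin{tabular}{|c|c|c|c|}\hline
Degree & Sets & Maps & Phases\\\hline
$1$ & Theorem~\ref{linear} & Gowers~\cite{Gowers} & Fourier analysis\\\hline
$k\geq2$ & Theorem~\ref{main} & Manners~\cite{MannersApprox} & Green--Tao--Ziegler~\cite{GTZ}\\\hline
\end{tabular}
\caption{Structure theorems in cyclic groups.}\label{table}
\end{table}

Let $G$ be a finite abelian group. For $t\in G^\ell$ and $\omega\subseteq[\ell]$, write $t_\omega=\sum_{i\in\omega}t_i$. An \emph{$\ell$-cube} is a tuple $(x+t_\omega)_{\omega\subseteq[\ell]}$. The Gowers norm $\|f\|_{\mathsf{U}^\ell}$ of a real function is the $2^\ell$-th root of $\ex_{x,t}\prod_\omega f(x+t_\omega)$.

The zero set of a polynomial of degree $k$ contains the last vertex of a $(k+1)$-cube whenever it contains all the others. Mili\'cevi\'c~\cite{Mil} showed, with an example built from Sidon sets, that this property alone does not force quadratic structure. Structure of lower order has to be excluded. The case $k=2$ of the next definition is due to Gowers; see~\cite{Mil}.

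\begin{defin}
Let $0<c\leq1$. A non-empty set $V\subseteq G$ is a \emph{$(c,\delta,\varepsilon)$-approximate variety of degree $k$} if $|V|=\delta|G|$, $\|\id_V-\delta\|_{\mathsf{U}^k}\leq\varepsilon$, and $V$ contains at least $c\delta^{2^{k+1}-1}|G|^{k+2}$ cubes of dimension $k+1$.
\end{defin}

For $k=1$ this is the hypothesis of Theorem~\ref{linear}. In general, when $\varepsilon$ is small, it says that a cube with all vertices but one in $V$ has its last vertex in $V$ with probability at least about $c$. Gowers conjectured that the approximate varieties of degree $2$ in $\mathbb{F}_p^n$ come from exact ones, and this was confirmed in~\cite{Mil}.

\begin{theorem}[Mili\'cevi\'c]\label{milthm}
Fix a prime $p\geq3$. For every $c$ there is $M$ with the following property. If $V\subseteq\mathbb{F}_p^n$ is a $(c,\delta,\varepsilon)$-approximate variety of degree $2$ and $\varepsilon\leq(\delta/2)^M$, then some quadratic variety $Q$ satisfies $|Q|\leq M|V|$ and $|Q\cap V|\geq|V|/M$.
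\end{theorem}

The bounds in~\cite{Mil} are explicit. The proof works with families of subspaces and bilinear maps, and as far as we know no result of this kind was available in cyclic groups, even for $k=2$. There we must first say what an exact variety is. We use the nil-polynomials of~\cite{MannersApprox} and the standard language of nilmanifolds~\cite{GTorbits}.

\begin{defin}\label{nildef}
Let $\cG/\Gamma$ be a filtered nilmanifold of degree at most $k$ with a Mal'cev basis. Let $g\colon\mathbb{Z}\to\cG$ be a polynomial sequence such that $g(n)\Gamma$ has period $N$. Let $r(n)$ be the element of $g(n)\Gamma$ whose Mal'cev coordinates lie in $[0,1)$. We call $r\colon\ZN\to\cG$ an \emph{orbit} of degree at most $k$.
\begin{itemize}
\item A \emph{cell} is a set $r^{-1}(B)$, where $B$ is a product of intervals of the form $[(i-1)/q,i/q)$.
\item A \emph{nil-polynomial} is a function $F\circ r$, where $F$ is a real polynomial of degree at most $k$ in the Mal'cev coordinates, and the coordinates of $\cG_i/\cG_{i+1}$ have weight $i$.
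\end{itemize}
These objects have \emph{complexity at most $M$} if the dimension of $\cG$, the heights of its structure constants and the denominators $q$ are at most $M$.
\end{defin}

The coefficients of $F$ are unrestricted, which is how a set of bounded complexity can have small density. For example, $\{n:\{n^k/N\}<1/m\}$ is the zero set of the nil-polynomial $m\{n^k/N\}-\{mn^k/N\}$, which lives on a two-dimensional torus however large the integer $m$ is. We can now state the main result.

\begin{theorem}\label{main}
For every $k\geq2$ there is $D=D(k)$, and for every $c$ there is $M=M(k,c)$, such that the following holds. Let $V\subseteq\ZN$ be a $(c,\delta,\varepsilon)$-approximate variety of degree $k$ with $\varepsilon\leq(c\delta/2)^D$. Then there are a cell $C$ and a nil-polynomial $\Psi$, of degree at most $k$ and complexity at most $M$, such that $Q=\{n\in C:\Psi(n)=0\}$ satisfies
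\[|Q|\leq M|V|\qquad\text{and}\qquad|Q\cap V|\geq|V|/M.\]
Moreover, if a $(k+1)$-cube in $C$ has all vertices but one in $Q$, then it lies in $Q$.
\end{theorem}

As in Theorem~\ref{linear}, $M$ does not depend on $\delta$. The uniformity required is polynomial, so the theorem covers densities as small as a negative power of $N$. In contrast with Theorem~\ref{milthm}, the exponent does not depend on $c$.

Most of the work goes into a combinatorial statement, which plays the part that the Balog--Szemer\'edi--Gowers theorem plays in Theorem~\ref{linear}. For a map $\phi$ defined on a subset of $G$, and for $t\in G^{k+1}$, put
\[\partial\phi(x,t)=\sum_{\emptyset\neq\omega\subseteq[k+1]}(-1)^{|\omega|+1}\phi(x+t_\omega).\]
Any statement about $\partial\phi(x,t)$ includes the assertion that all its terms are defined. If $\phi$ is a polynomial of degree $k$, then $\partial\phi(x,t)=\phi(x)$.

\begin{theorem}\label{bsg}
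For every $k\geq2$ there is $D=D(k)$ such that the following holds. Let $G=\mathbb{F}_p^n$, where $p\geq D$ and $n\geq1$. Let $V\subseteq G$ be a $(c,\delta,\varepsilon)$-approximate variety of degree $k$ with $\varepsilon\leq(c\delta/2)^D$, and put $K=2/c$. Then there are a set $W\subseteq G$ with $K^{-D}|V|\leq|W|\leq|W+W|\leq K^D|V|$, an element $u\in G$ and a map $\phi\colon X\to G$, where $X\subseteq G$, such that
\begin{itemize}
\item[\textbf{(i)}] $\partial\phi(x,t)\in u+W$ for at least $K^{-D}|V||G|^{k+1}$ pairs $(x,t)\in V\times G^{k+1}$;
\item[\textbf{(ii)}] for every $B\subseteq G$, we have $\partial\phi(x,t)\in B$ for at most $K^D|B+W||G|^{k+1}$ pairs $(x,t)\in G\times G^{k+1}$.
\end{itemize}
\end{theorem}

Thus, up to factors $K^{O(1)}$, the set $V$ is the set of points at which $\phi$, extrapolated as though it were a polynomial, often takes a value in $u+W$.

Theorem~\ref{bsg} has polynomial bounds, but we do not track the dependence of $M$ on $c$ in Theorem~\ref{main}. Nor do we treat small characteristic, so Theorem~\ref{milthm} is not a special case of our results.

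\subsection{Proof overview}

Pretend that $V$ is the zero set of a polynomial $\varphi$ of degree $k$, with values in a group of order $1/\delta$ and with multilinear form $\beta$. For a typical $h\in G^{k-1}$, the map $a\mapsto\beta(h,a)$ identifies this unknown group with a quotient $G/W$. We want $\phi(z)$ to be an element $a$ for which $\beta(h,a)=(-1)^k\varphi(z)$. That equation can be witnessed by a configuration of points of $V$, which we call a link.

Upper bounds for numbers of configurations follow from uniformity. The difficulty lies in lower bounds, since the hypothesis provides only one. \textbf{Step 1} (Theorem~\ref{tightthm}) derives from it the correct lower bound for every down-closed set of vertices in a cube of any dimension.

In \textbf{Step 2} we prove Theorem~\ref{bsg}. On a large cube, $\varphi$ is a polynomial with coefficients indexed by sets of at most $k$ directions. Omitting the vertices that contain a given $k$-set frees one coefficient. We omit one such set for each degree of freedom of a $(k+1)$-cube with a vertex in $V$, and read the freed coefficients in two ways. One reading is a generic cube $(z_\omega)$. The other is a tuple $(a_\omega)$ which satisfies a linear equation, and in which $a_\omega$ is linked to $z_\omega$. Submodularity then shows that $z_\omega$ and $h$ nearly determine $a_\omega$ modulo $W$.

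In \textbf{Step 3} we apply Manners's theorem on approximate polynomials. It describes $\phi$ only on a dense set, which might miss the sparse set $V$ altogether. We therefore prove that the distribution of $\partial\phi(x,\cdot)$ is described by nil-polynomials at \emph{every} point $x$ (Proposition~\ref{pointwise}).

Several ideas have earlier sources. Bounding a dependent configuration by dropping terms, and fixing one index to serve as a model for the target group, both come from~\cite{Mil}. Inequalities between numbers of cubes of different dimensions were studied by Shkredov~\cite{Shkredov}. The use of submodularity follows the entropic calculus of Tao~\cite{TaoEntropy}, and gluing popular configurations is central to the work of Gowers and Long~\cite{GowersLong}. Proposition~\ref{pointwise} is an analogue for maps of the continuity of dual functions in the Host--Kra theory~\cite{HostKra}.

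\section{Preliminaries}

\noindent\textbf{Notation.} We abbreviate $h_1,\dots,h_{k-1}$ to $h$, and similarly for other tuples. A map \emph{respects} a cube if it is defined at all vertices and its alternating sum over them vanishes.

We use two standard consequences of the Cauchy--Schwarz inequality. First, a subset of $G^j$ of density $\beta$ contains at least $\beta^{2^j}|G|^{2j}$ boxes $\prod_i\{t_i,t_i'\}$. Second, if $|b_i|\leq1$ and $b_i$ does not depend on $t_i$, then for every $x$
\begin{equation}\label{box}
\Big|\ex_{t\in G^j}f(x+t_{[j]})\prod_{i\in[j]}b_i(t)\Big|\leq\|f\|_{\mathsf{U}^j}.
\end{equation}
We also use the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality, both with polynomial bounds~\cite{TaoVu}. The next result is the polynomial form of the true complexity conjecture of Gowers and Wolf.

\begin{theorem}[Manners~\cite{MannersTrue}]\label{true}
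Let $k\geq2$, and let $\psi_1,\dots,\psi_r$ be integer linear forms whose $k$-th powers are linearly independent. There is $\gamma>0$ such that, for all sufficiently large $p$, all $n$ and all $f_i\colon\mathbb{F}_p^n\to[-1,1]$,
\[\Big|\ex_{\mathbf{x}}\prod_if_i(\psi_i(\mathbf{x}))\Big|\leq\min_i\|f_i\|_{\mathsf{U}^k}^{\gamma}.\]
\end{theorem}

The rest of this section is needed only in Step 3. Let $\cG/\Gamma$ have degree at most $s$, and let $\HK$ be its Host--Kra group of $(s+1)$-cubes. We recall the following facts~\cite{GTorbits,GTZ,HostKra}.
\begin{itemize}
\item The group $\HK$ is closed and contains the constant tuples. Its intersection with $\Gamma^{2^{s+1}}$ is cocompact in it. Polynomial sequences map cubes in $\mathbb{Z}$ into $\HK$.
\item On the image of $\HK$ in $(\cG/\Gamma)^{2^{s+1}}$, the last coordinate is a continuous function of the others.
\item The polynomials $F$ of weighted degree at most $s$ are the continuous functions whose alternating sum vanishes on $\HK$. In particular, $F(\,\cdot\,\gamma)$ is again such a polynomial for every $\gamma\in\Gamma$.
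\end{itemize}
Taking products of nilmanifolds, we see that intersections of cells are cells and sums of nil-polynomials are nil-polynomials, with controlled complexity.

\begin{theorem}[Manners~\cite{MannersApprox}]\label{approxpoly}
For $s\geq0$ and $\eta>0$ there is $M$ with the following property. If $Y\subseteq\ZN$ and $f\colon Y\to\mathbb{R}$ respects at least $\eta N^{s+2}$ cubes of dimension $s+1$, then $f$ agrees at $N/M$ or more points with a nil-polynomial of degree at most $s$ and complexity at most $M$.
\end{theorem}

Manners allows $r(n)$ to be any bounded representative of $g(n)\Gamma$. Such a representative differs from ours by one of boundedly many elements of $\Gamma$, so the form above follows by pigeonholing. The case $s=0$ is trivial. Next is the usual consequence of the inverse theorem with periodic nilsequences; see~\cite{MannersApprox,CandelaSisask}.

\begin{theorem}[Weak regularity]\label{weakreg}
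For $s\geq0$ and $\eta>0$ there is $M$ with the following property. For every $w\colon\ZN\to[0,1]$ there are an orbit $r$, of degree at most $s$ and complexity at most $M$, and an $M$-Lipschitz function $H\colon\cG/\Gamma\to[0,1]$, such that $\|w-H(r(\cdot)\Gamma)\|_{\mathsf{U}^{s+1}}\leq\eta$.
\end{theorem}

\begin{lemma}\label{cells}
Let $r$ be an orbit of degree at most $s$ and complexity at most $M$, and let $\eta>0$. Partition $\ZN$ into cells of $r$ with a denominator $q$ that is large enough in terms of $s,M,\eta$. Put $\sigma=[s+1]$ and choose a cell $C_\omega$ for each $\omega\subseteq\sigma$.
\begin{itemize}
\item[\textbf{(i)}] For each nil-polynomial $\Psi=F\circ r$ of degree at most $s$ there are nil-polynomials $\Psi_\omega$ on $r$ such that $\Psi(x_\sigma)=\sum_{\omega\subsetneq\sigma}\Psi_\omega(x_\omega)$ for all cubes $(x_\omega)$ with $x_\omega\in C_\omega$. Also, $\Psi$ respects all $(s+1)$-cubes that lie in a single cell.
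\item[\textbf{(ii)}] If $H$ is $M$-Lipschitz, then $H(r(x_\sigma)\Gamma)$ varies by at most $\eta$ over the cubes with $x_\omega\in C_\omega$ for all $\omega\neq\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
There are finitely many nilmanifolds of complexity at most $M$, so we may fix one. For each cube, the tuple $(r(x_\omega))$ lies in a coset $\HK\gamma$ with $\gamma\in\Gamma^{2^{s+1}}$. By cocompactness, only finitely many such cosets meet the closure of the fundamental domain, and they meet it in disjoint compact sets. So for large $q$ the coset depends only on the cells $C_\omega$.

Hence there are $\gamma_\omega\in\Gamma$ with $(r(x_\omega)\gamma_\omega)\in\HK$ for all our cubes. Multiplying by a constant tuple, we may take $\gamma_\sigma=1$. Now put $\Psi_\omega=(-1)^{|\sigma\setminus\omega|+1}F(r(\cdot)\gamma_\omega)$. If all the cells coincide, a constant cube shows that the coset is $\HK$ itself. This proves \textbf{(i)}, and \textbf{(ii)} follows from uniform continuity.
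\end{proof}

\section{From approximate varieties to tight systems of linear forms}

In this section and the next, $G,V,K$ are as in Theorem~\ref{bsg}, and we put $N=|G|$ and $\mu=\delta^{-1}\id_V$. Only finitely many systems of linear forms will be used for each $k$. Implied constants depend on these systems alone, and $D$ is large in terms of them.

If $\delta>1/2$, Theorem~\ref{bsg} holds with $W=G$ and $\phi=0$, so we assume that $\delta\leq1/2$. Parseval's identity then gives
\begin{equation}\label{Nlarge}
\varepsilon^4\geq\|\id_V-\delta\|_{\mathsf{U}^2}^4\geq\delta^2/4N,\qquad\text{so}\qquad N\geq(K/\delta)^{D}.
\end{equation}

\subsection{Elementary estimates}

A \emph{system} $\cV$ is a finite set of integer linear forms. Let $U(\cV)$ be the rational span of their $k$-th powers, and call its dimension the \emph{rank} of $\cV$. The system is \emph{independent} if its rank is $|\cV|$. A \emph{copy} of $\cV$ is an assignment of elements of $G$ to the variables under which every form takes a value in $V$. Let $\tau(\cV)$ be the proportion of assignments that are copies.

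For an independent system, Theorem~\ref{true} gives
\begin{equation}\label{indep}
\ex\prod_{\psi\in\cV}\mu(\psi)=1+O(\delta^{-|\cV|}\varepsilon^\gamma).
\end{equation}
Passing to a maximal independent subsystem, we deduce that every system satisfies
\begin{equation}\label{upper}
\tau(\cV)\leq2\delta^{\operatorname{rank}\cV}.
\end{equation}
We say that $\cV$ is \emph{tight} if $\tau(\cV)\geq K^{-O(1)}\delta^{\operatorname{rank}\cV}$.

For a discrete random variable $Y$, let $p(Y)$ be the probability of the value that $Y$ takes. This is itself a random variable. For non-negative random variables, write $A\lesssim B$ if, for every $\eta\in(0,1)$, we have $A\leq(K/\eta)^{O(1)}B$ with probability at least $1-\eta$. Boundedly many such relations can be chained and multiplied.

\begin{lemma}\label{prob}
Let $Y,Z,Z'$ be random variables with finite ranges.
\begin{itemize}
\item[\textbf{(i)}] If, given $Y$, the variable $Z$ takes at most $n(Y)$ values, then $p(Y)\lesssim n(Y)p(Y,Z)$.
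\item[\textbf{(ii)}] $p(Y,Z)p(Y,Z')\lesssim p(Y)p(Y,Z,Z')$.
\end{itemize}
\end{lemma}

\begin{proof}
In each case the ratio of the left side to the right side has expectation at most $1$. Apply Markov's inequality.
\end{proof}

We use \textbf{(i)} also with $Y$ constant. Now let $L$ be a set of forms that is part of a unimodular change of variables. Let $U_L$ consist of those elements of $U(\cV)$ that are polynomials in the forms of $L$. The \emph{double} of $\cV$ over $L$ is obtained by taking the forms of $L$ as variables and duplicating all other variables. The two copies of $U(\cV)$ meet in $U_L$, so the double has rank $2\operatorname{rank}\cV-\dim U_L$.

\begin{lemma}\label{marginal}
Let $\cV$ be tight, and evaluate $L$ at a uniformly random copy of $\cV$. Put $q=N^{-|L|}\delta^{-\dim U_L}$. Then $p(L)\lesssim q$, and $\mathbb{P}(L\in B)\leq K^{O(1)}(q|B|)^{1/2}$ for every $B\subseteq G^L$.
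\end{lemma}

\begin{proof}
The expectation of $p(L)$ is the probability that two independent copies agree on $L$. It equals $N^{-|L|}\tau(\cV')/\tau(\cV)^2$, where $\cV'$ is the double. By~\eqref{upper} and tightness, this is at most $K^{O(1)}q$. The two assertions follow from Markov's inequality and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Down-closed systems}

For a form $y$ and a set of forms $I$, write $\Sigma I$ for the sum of the members of $I$, and put
\[e(y;I)=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}(y+\Sigma I')^k.\]
When these forms are distinct variables, $e(y;I)$ is the part of $(y+\Sigma I)^k$ that involves every member of $I$. It vanishes if $|I|>k$, equals $k!\prod I$ if $|I|=k$, and involves $y$ if $|I|<k$.

Let $J$ be a set of variables, called \emph{generators}, and let $x$ be a further variable. For a non-empty down-closed family $\Delta$ of subsets of $J$, put $\cV_\Delta=\{x+\Sigma I:I\in\Delta\}$. The elements $e(x;I)$ with $I\in\Delta$ and $|I|\leq k$ form a basis of $U(\cV_\Delta)$.

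\begin{theorem}[\textbf{Step 1}]\label{tightthm}
If $|J|\geq k+1$, then $\cV_\Delta$ is tight.
\end{theorem}

\begin{proof}
We first treat the full $\ell$-cube, with generators $t_1,\dots,t_\ell$. Let $\tau_\ell$ be its density and $r_\ell=\sum_{i\leq k}\binom\ell i$ its rank. It is tight for $\ell=k+1$ by hypothesis. Suppose that it is tight for some $\ell\geq k+1$.

For $s\in G^k$ put $\rho(s)=\ex_x\prod_{\omega\subseteq[k]}\mu(x+s_\omega)$, and call $s$ \emph{popular} if $\rho(s)\geq\eta/\delta$. The density of $(k+1)$-cubes in $V$ whose first $k$ sides are not popular is
\[\delta^{2^{k+1}}\ex_s\rho(s)^2\id(\rho(s)<\eta/\delta)\leq2\eta\delta^{2^{k+1}-1}.\]
Let $L$ consist of $x$ and any $k+1$ generators. Setting the other generators to zero shows that $\dim U_L\leq2^{k+1}-1$. By Lemma~\ref{marginal}, any given $k$ sides of a random $\ell$-cube in $V$ are unpopular with probability at most $K^{O(1)}\eta^{1/2}$. So for a suitable $\eta=K^{-O(1)}$, at least half of the $\ell$-cubes in $V$ have $t\in T$, where $T$ is the set of $t\in G^\ell$ all of whose $k$-subtuples are popular.

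The system of forms $x_S+t_\omega$, with $|S|=k$, $\omega\subseteq S$ and a separate variable $x_S$ for each $S$, is independent. Hence~\eqref{indep} bounds the density of $T$ by
\[(\delta/\eta)^{\binom\ell k}\ex_t\prod_{|S|=k}\rho\big((t_i)_{i\in S}\big)\leq2(\delta/\eta)^{\binom\ell k}.\]
An $(\ell+1)$-cube is a pair of $\ell$-cubes with the same sides. By the Cauchy--Schwarz inequality, $\tau_{\ell+1}\geq K^{-O(1)}\tau_\ell^2\delta^{-\binom\ell k}$. Since $r_{\ell+1}=2r_\ell-\binom\ell k$, the $(\ell+1)$-cube is tight.

For general $\Delta$, let $\Delta'$ be obtained by adding all missing sets of size at most $k$. Then $\tau(\cV_{\Delta'})\geq\tau_{|J|}$, and the ranks are equal, so $\cV_{\Delta'}$ is tight. Remove the added sets one at a time, largest first. When a set $I$ is removed, every other remaining set omits an element of $I$. By~\eqref{box}, applied in the variables of $I$, the densities before and after the removal satisfy
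\[|\tau_{\mathrm{before}}-\delta\tau_{\mathrm{after}}|\leq\|\id_V-\delta\|_{\mathsf{U}^{|I|}}\leq\varepsilon.\]
The rank drops by one, so tightness is preserved.
\end{proof}

\subsection{Frames}

To apply Lemma~\ref{marginal} to $\cV_\Delta$ we need to bound $\dim U_L$. Call an integer form a \emph{point} if its coefficient of $x$ is $1$, and a \emph{side} if that coefficient is $0$. A \emph{frame} is a set $\cX$ of points and sides with two properties.
\begin{itemize}
\item Each member has a \emph{private} generator, whose coefficient is $1$ in that member and $0$ in the other members.
\item No set in $\Delta$ contains the private generators of two points.
\end{itemize}
Replacing the private generators by the members of $\cX$ is a unimodular change of variables.

A subset of $\cX$ is a \emph{simplex} if its private generators form a set in $\Delta$. Let $E(\cX)$ be the span of
\begin{itemize}
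\item the elements $e(z;I)$, where $z$ is a point, $\{z\}\cup I$ is a simplex and $|I|<k$, and
\item the products $\prod I$, where $I$ is a simplex consisting of $k$ sides.
\end{itemize}
These elements are linearly independent. Write $\nu(\cX)=\dim E(\cX)$ for their number.

\begin{lemma}\label{frame}
For every frame, $U_\cX\subseteq E(\cX)$.
\end{lemma}

\begin{proof}
Take a new variable $\xi$ and make the following substitution. Send $x$ to $\xi$, the private generator of a point $z$ to $z-\xi$, the private generator of a side to that side, and every other generator to $0$. This fixes each member of $\cX$, and hence each $u\in U_\cX$. It sends each form of $\cV_\Delta$ to $z+\Sigma I$ with $\{z\}\cup I$ a simplex, or to $\xi+\Sigma I$ with $I$ a simplex of sides.

So $u$ is a combination of the corresponding elements $e(z;I)$ and $e(\xi;I)$. Since $u$ does not involve $\xi$, the elements $e(\xi;I)$ with $|I|<k$ have coefficient zero. The remaining ones lie in $E(\cX)$.
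\end{proof}

\section{From tight systems to approximate polynomials}

This section carries out \textbf{Step 2}, the proof of Theorem~\ref{bsg}.

\subsection{Links}

For variables $z$, $y$, $g=(g_1,\dots,g_k)$ and $f=(f_1,\dots,f_k)$, the \emph{link} is the system
\[\mathcal{C}=\{z+g_I,\ y+g_I,\ y+f_I:\emptyset\neq I\subseteq[k]\}.\]
Put $\kappa=|\mathcal{C}|=3(2^k-1)$ and $\Phi(z,f)=\ex_{y,g}\prod_{\psi\in\mathcal{C}}\mu(\psi)$.

Let $E$ be the span of $U(\mathcal{C})$, $z^k$ and $y^k$. It has a basis consisting of $e(z;I)$ and $e(y;I)$ for $I\subsetneq g$, of $e(y;I)$ for $\emptyset\neq I\subsetneq f$, and of $\prod g$ and $\prod f$. Thus $\dim E=\kappa+1$. The identities
\[e(z;g)=e(y;g)=k!\textstyle\prod g,\qquad e(y;f)=k!\prod f\]
show that $z^k$, $\prod g$, $y^k$ and $\prod f$ are non-zero multiples of one another modulo $U(\mathcal{C})$. So $U(\mathcal{C})$ and any one of them span $E$. It follows that
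\begin{equation}\label{linkindep}
\mathcal{C}\text{ is independent, and }\textstyle\prod f\notin U(\mathcal{C}).
\end{equation}

For $h\in G^{k-1}$ and $s\in G$, let $\Theta(h,s)$ be the average of $\prod_{\emptyset\neq\omega\subseteq[k+1]}\Phi(x+t_\omega,h,s_\omega)$ over all $x$, all $t$, and all families $(s_\omega)$ with $\sum_\omega(-1)^{|\omega|+1}s_\omega=s$. Here the $s_\omega$ are separate variables.

\begin{claim}\label{theta}
We have $\ex_{h,s}(\Theta(h,s)-1)^2\leq\delta^{-O(1)}\varepsilon^{\Omega(1)}$.
\end{claim}

\begin{proof}
The function $\Theta$ counts copies of a union of links, one for each $\omega$, each with its own variables $y,g$. Take a linear combination $\sum_\omega u_\omega$ of the $k$-th powers of their forms, where $u_\omega$ comes from the link of $\omega$. Suppose that it is a polynomial in $h$ and $s$.

The variables $y,g$ of a link appear nowhere else, so
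\[u_\omega=\alpha_\omega(x+t_\omega)^k+\beta_\omega h_1\cdots h_{k-1}s_\omega.\]
Consequently $\sum_{\omega\neq\emptyset}\alpha_\omega(x+t_\omega)^k=0$. The only linear relation among the $2^{k+1}$ powers $(x+t_\omega)^k$ involves $\omega=\emptyset$, so every $\alpha_\omega$ vanishes. By~\eqref{linkindep}, the whole combination is trivial.

Thus the union of links and its double over $\{h,s\}$ are both independent. Expand the square and apply~\eqref{indep}.
\end{proof}

\subsection{One large configuration}

We now define a down-closed family $\Delta$. Let $\mathcal{S}$ be the set of non-empty proper subsets of $[k+1]$. The \emph{core} generators are $d_i^S$ for $S\in\mathcal{S}$ and $i\in[k]$. Put $T_S=\{d_1^S,\dots,d_k^S\}$. The other generators are
\[n_0,\dots,n_{k+1};\qquad m_1,\dots,m_{k-1},m,m';\qquad b_i^\alpha\quad(0\leq i\leq k,\ \alpha\in\{0,1\}).\]
A set of generators belongs to $\Delta$ if it contains no $T_S$ and its non-core part lies in a set of one of the forms
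\begin{gather*}
\{n_0,\dots,n_{k+1},b_1^{\alpha_1},\dots,b_k^{\alpha_k}\},\qquad\{b_0^{\alpha_0},b_1^{\alpha_1},\dots,b_k^{\alpha_k}\},\\
\{b_0^{\alpha_0},m_1,\dots,m_{k-1},m\},\qquad\{b_0^{\alpha_0},m_1,\dots,m_{k-1},m'\}.
\end{gather*}
By Theorem~\ref{tightthm}, $\cV_\Delta$ is tight. From now on, all forms are evaluated at a uniformly random copy of it.

For each $S\in\mathcal{S}$ fix a surjection $\pi_S\colon[k]\to S$. For $j\in[k+1]$ and $\omega\subseteq[k+1]$ define
\[v=x+n_0,\qquad t_j=n_j+\sum_{(S,i):\,\pi_S(i)=j}d_i^S,\qquad z_\omega=v+t_\omega.\]
Then $v\in\cV_\Delta$, and $z_\omega$ involves all of $T_S$ exactly when $S\subseteq\omega$. In the next definitions, $S$ always ranges over $\mathcal{S}$:
\begin{align*}
h_i&=m_i-\sum_Sd_i^S\quad(i<k),&a_\omega&=m-\sum_{S\subseteq\omega}d_k^S,\qquad w=m'-m,\\
g_{\omega,i}^\alpha&=b_i^\alpha-\sum_{S\subseteq\omega}d_i^S\quad(i\in[k]),&y_\omega^\alpha&=x+b_0^\alpha+\sum_S\sum_{i<k}d_i^S+\sum_{S\subseteq\omega}d_k^S.
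\end{align*}
Put also $a_\omega'=a_\omega+w$. Each $S$ is a non-empty proper subset of $[k+1]$, so
\begin{equation}\label{linearrel}
\sum_{\omega\neq\emptyset}(-1)^{|\omega|+1}a_\omega=m.
\end{equation}

Fix $\omega\neq\emptyset$ and $\alpha_0,\dots,\alpha_k\in\{0,1\}$. Consider the link with
\[z=z_\omega,\qquad y=y_\omega^{\alpha_0},\qquad g_i=g_{\omega,i}^{\alpha_i},\qquad f=(h,a_\omega).\]
All its forms belong to $\cV_\Delta$. Indeed, their coefficients are $0$ or $1$, and their non-core parts are of the permitted kinds. For $S\subseteq\omega$, adding $g_i$ or $f_i$ cancels $d_i^S$. For $S\not\subseteq\omega$, neither $z$ nor $y$ involves all of $T_S$. The same holds with $a_\omega'$ in place of $a_\omega$.

Let $\theta_S$ be the functional that extracts the coefficient of the monomial $\prod T_S$. It vanishes on $U(\cV_\Delta)$, whereas $\theta_S(z_\omega^k)=k!\,\id(S\subseteq\omega)$. So Lemmas~\ref{marginal} and~\ref{frame} give the following for every frame $\cX$:
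\begin{align}
p(\cX)&\lesssim N^{-|\cX|}\delta^{-\nu(\cX)},\label{fr0}\\
p(\cX)&\lesssim N^{-|\cX|}\delta^{1-\nu(\cX)}\qquad\text{if $z_\omega$ is a point of $\cX$ for some $\omega\neq\emptyset$}.\label{fr1}
\end{align}
In all frames below, the private generator of a form is the first non-core generator in its definition. For $z_\omega$ it is $n_0$, and for $a_\omega'$ it is $m'$.

\begin{claim}\label{spread}
For $\omega\neq\emptyset$ we have
\begin{gather*}
N^{1-k}\lesssim p(h)\lesssim N^{1-k},\qquad p(z_\omega,h)\lesssim N^{-k},\\
p(z_\omega,h,a_\omega,w)\lesssim\delta^{-2}N^{-k-2},\qquad p(v,t,h,m)\lesssim\delta^{-2}N^{-2k-2}.
\end{gather*}
\end{claim}

\begin{proof}
The lower bound is Lemma~\ref{prob}\textbf{(i)}. The frames $\{h\}$, $\{z_\omega,h\}$ and $\{z_\omega,h,a_\omega,a_\omega'\}$ have $\nu=0$, $1$ and $3$ respectively, so~\eqref{fr0} and~\eqref{fr1} give the next three bounds.

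For $\cX=\{v,t,h,m\}$, the simplices are the subsets of $\{v,t\}$ and of $\{h,m\}$. Hence $\nu(\cX)=2^{k+1}$, and $E(\cX)$ contains every $z_\omega^k$. The matrix $(\theta_S(z_\omega^k))_{S,\omega\in\mathcal{S}}$ is triangular with non-zero diagonal. So the $2^{k+1}-2$ functionals $\theta_S$ are independent on $E(\cX)$, and $\dim U_\cX\leq2$. Apply Lemma~\ref{marginal}.
\end{proof}

The next two claims go in the opposite direction, and show that certain marginals are concentrated.

\begin{claim}\label{conc1}
We have $p(h,m)\gtrsim\delta^{-1}N^{-k}$ and $p(h,w)\gtrsim\delta^{-1}N^{-k}$.
\end{claim}

\begin{proof}
Write $y^\alpha=y_\emptyset^\alpha$. The $k$-cube with base $y^\alpha$ and sides $(h,m)$ lies in $V$. By~\eqref{upper} and Lemma~\ref{prob}\textbf{(i)}, $p(y^\alpha,h,m)\gtrsim\delta^{-2^k}N^{-k-1}$. The frame $\{y^0,y^1,h,m\}$ has $\nu=2^{k+1}-1$, so $p(y^0,y^1,h,m)\lesssim\delta^{1-2^{k+1}}N^{-k-2}$. Lemma~\ref{prob}\textbf{(ii)} now gives the first bound.

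For the second, use the bases $y^\alpha+m$ and the sides $(h,w)$, with private generators $b_0^\alpha$, $m_i$ and $m'$.
\end{proof}

\begin{claim}\label{conc2}
For $\omega\neq\emptyset$ we have $\Phi(z_\omega,h,a_\omega)\gtrsim\delta^{-1}$ and $\Phi(z_\omega,h,a_\omega')\gtrsim\delta^{-1}$.
\end{claim}

\begin{proof}
By symmetry it suffices to treat $a_\omega$. Write $o_0^\alpha=y_\omega^\alpha$ and $o_i^\alpha=g_{\omega,i}^\alpha$ for $i\in[k]$. For $A\subseteq\{0,\dots,k\}$ and a choice of $(\alpha_i)_{i\in A}$, consider the frame
\[\cX=\{z_\omega,h,a_\omega\}\cup\{o_i^{\alpha_i}:i\in A\}.\]
We show by downward induction on $|A|$ that
\begin{equation}\label{elim}
p(\cX)\gtrsim N^{-|\cX|}\delta^{1-\nu(\cX)}.
\end{equation}

If $A=\{0,\dots,k\}$, then $\nu(\cX)=\kappa+1$ and the values of $\cX$ form a copy of the link. There are at most $2\delta^\kappa N^{|\cX|}$ such copies, so~\eqref{elim} follows from Lemma~\ref{prob}\textbf{(i)}.

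Otherwise choose $i\notin A$ and put $\cX^\alpha=\cX\cup\{o_i^\alpha\}$. No simplex contains both $o_i^0$ and $o_i^1$, so
\[\nu(\cX^0\cup\cX^1)=\nu(\cX^0)+\nu(\cX^1)-\nu(\cX).\]
By Lemma~\ref{prob}\textbf{(ii)}, $p(\cX)\gtrsim p(\cX^0)p(\cX^1)/p(\cX^0\cup\cX^1)$. Use the induction hypothesis in the numerator and~\eqref{fr1} in the denominator. This gives~\eqref{elim}.

Taking $A=\emptyset$, for which $\nu=2$, we get $p(z_\omega,h,a_\omega)\gtrsim\delta^{-1}N^{-k-1}$. Given these values, there are $\Phi(z_\omega,h,a_\omega)\delta^\kappa N^{k+1}$ ways to complete the link. Lemma~\ref{prob}\textbf{(i)} and~\eqref{fr1}, applied to a full frame, give
\[\delta^{-1}N^{-k-1}\lesssim\Phi(z_\omega,h,a_\omega)\,\delta^\kappa N^{k+1}\cdot\delta^{-\kappa}N^{-2k-2},\]
which is the claim.
\end{proof}

\subsection{Finding the map}

\begin{proof}[Proof of Theorem~\ref{bsg}]
By~\eqref{linkindep} and~\eqref{indep}, $\Phi$ has mean at most $2$. Together with $p(z_\omega,h)\lesssim N^{-k}$ and Markov's inequality, this gives $\ex_a\Phi(z_\omega,h,a)\lesssim1$. By Claim~\ref{theta} and Lemma~\ref{marginal}, with probability at least $0.99$ the random $h$ satisfies
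\begin{equation}\label{goodh}
\ex_s(\Theta(h,s)-1)^2\leq\delta^2.
\end{equation}

Combining these facts with Claims~\ref{spread}--\ref{conc2}, we find $R=K^{O(1)}$, a value of $h$ satisfying~\eqref{goodh}, and an event $\cE$ that has probability at least $1/2$ given $h$, with the properties listed below. From now on all probabilities are conditioned on $h$, and we write
\[A(z)=\{a\in G:\Phi(z,h,a)\geq1/(R\delta)\}.\]
On $\cE$, for every $\omega\neq\emptyset$:
\begin{itemize}
\item[\textbf{(a)}] $w$ and $m$ lie in fixed sets $Z$ and $Z'$ respectively, each of size at most $R\delta N$;
\item[\textbf{(b)}] $a_\omega\in A(z_\omega)$, $a_\omega+w\in A(z_\omega)$ and $|A(z_\omega)|\leq R^2\delta N$;
\item[\textbf{(c)}] $p(z_\omega,a_\omega,w)\leq R\delta^{-2}N^{-3}$ and $p(v,t,m)\leq R\delta^{-2}N^{-k-3}$.
\end{itemize}

\noindent\textbf{The approximate group.} Let $Z_1$ be the set of $s\in Z$ with $\mathbb{P}(\cE,\,w=s)\geq1/(4R\delta N)$. Then $\mathbb{P}(\cE,\,w\in Z_1)\geq1/4$. By \textbf{(b)} and \textbf{(c)}, there is $z$ with $|A(z)|\leq R^2\delta N$ for which at least $(\delta N)^2/4R$ pairs $(a,s)\in A(z)\times Z_1$ satisfy $a+s\in A(z)$. Two applications of the Cauchy--Schwarz inequality show that $Z_1$ contains $K^{-O(1)}(\delta N)^3$ additive quadruples.

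The Balog--Szemer\'edi--Gowers theorem gives $W_0\subseteq Z_1$ with $|W_0|\geq K^{-O(1)}\delta N$ and $|W_0+W_0|\leq K^{O(1)}\delta N$. By the definition of $Z_1$,
\[\beta:=\mathbb{P}(\cE,\,w\in W_0)\geq K^{-O(1)}.\]
Put $W=2^{k+1}W_0-2^{k+1}W_0$, an iterated sumset. By the Pl\"unnecke--Ruzsa inequality, $W$ and $W+W$ have the required sizes.

\medskip\noindent\textbf{The map.} Put $\lambda=2^{-k-2}R^{-3}\beta$. Call a pair $(z,a)$ \emph{rich} if
\[|A(z)|\leq R^2\delta N\qquad\text{and}\qquad|(a+W_0)\cap A(z)|\geq\lambda\delta N.\]
Suppose that $\cE$ holds, that $w\in W_0$, and that $(z_\omega,a_\omega)$ is not rich. By \textbf{(b)}, the triple $(z_\omega,a_\omega,w)$ then lies in a set of size at most $N\cdot R^2\delta N\cdot\lambda\delta N$. By \textbf{(c)}, this has probability at most $R^3\lambda$. So with probability at least $\beta/2$, the event $\cE$ holds and all the pairs $(z_\omega,a_\omega)$ are rich.

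By \textbf{(a)} and \textbf{(c)}, the probability that $\cE$ holds and two of the $z_\omega$ coincide is $O(R^2/N)$. This is at most $\beta/4$ by~\eqref{Nlarge}.

Let $X$ be the set of $z$ that occur in a rich pair. For $z\in X$, take a maximal family of elements $a$ such that $(z,a)$ is rich and the sets $a+W_0$ are disjoint. Call these elements the \emph{centres} of $z$. There are at most $R^2/\lambda$ of them. Whenever $(z,a)$ is rich, $a$ differs from some centre by an element of $W_0-W_0$.

Choose $\phi(z)$ uniformly among the centres of $z$, independently for each $z$. By averaging, there is a choice of $\phi$ for which, with probability $K^{-O(1)}$, the event $\cE$ holds and $\phi(z_\omega)-a_\omega\in W_0-W_0$ for all $\omega\neq\emptyset$. In that case~\eqref{linearrel} gives $\partial\phi(v,t)\in m+W$.

By \textbf{(c)}, at least $K^{-O(1)}\delta^2N^{k+3}$ triples $(v,t,m)\in V\times G^{k+1}\times Z'$ have this property. Taking for $u$ the most frequent value of $m$ proves \textbf{(i)}.

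\medskip\noindent\textbf{The upper bound.} For $z\in X$ the pair $(z,\phi(z))$ is rich, so
\[\ex_a\Phi(z,h,a)\,\id(a\in\phi(z)+W_0)\geq\lambda/R.\]
Let $B$ be non-empty. If $\partial\phi(x,t)\in B$ and $s_\omega\in\phi(x+t_\omega)+W_0$ for all $\omega\neq\emptyset$, then $\sum_\omega(-1)^{|\omega|+1}s_\omega$ lies in a fixed translate $B'$ of $B+W$. Using~\eqref{goodh}, we obtain
\[\mathbb{P}_{x,t}\big(\partial\phi(x,t)\in B\big)\leq(R/\lambda)^{2^{k+1}-1}\ex_s\Theta(h,s)\id_{B'}(s)\leq K^{O(1)}\Big(\frac{|B+W|}{N}+\delta\Big).\]
Since $|B+W|\geq|W|\geq K^{-O(1)}\delta N$, this proves \textbf{(ii)}.
\end{proof}

\section{Structure of approximate varieties}

We return to $\ZN$. The next proposition makes no reference to $V$. What matters is that its conclusion holds at every point.

\begin{proposition}[\textbf{Step 3}]\label{pointwise}
For every $k$ and $\eta>0$ there is $M$ such that the following holds. Let $\Delta$ be a non-empty down-closed family of subsets of $[k+1]$. For each non-empty $\omega\in\Delta$, let $w_\omega\colon\ZN\to[0,1]$ and $f_\omega\colon\ZN\to\mathbb{R}$. Put
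\[\Lambda(x,u)=\ex_{t\in\ZN^{k+1}}\ \prod_\omega w_\omega(x+t_\omega)\ \id\Big(\sum_\omega f_\omega(x+t_\omega)=u\Big).\]
Then there are numbers $\alpha_i\in[0,1]$, cells $C_i$ and nil-polynomials $\Psi_i$ for $i\in[M]$, of degree at most $k$ and complexity at most $M$, such that
\[\Big|\Lambda(x,u)-\sum_{i\in[M]}\alpha_i\id_{C_i}(x)\id(\Psi_i(x)=u)\Big|\leq\eta\qquad\text{for all }x\in\ZN\text{ and }u\in\mathbb{R}.\]
\end{proposition}

\begin{proof}
We use induction on $|\Delta|$. If $\Delta=\{\emptyset\}$, then $\Lambda(x,u)=\id(u=0)$. Otherwise, let $\sigma$ be a maximal member of $\Delta$ and put $j=|\sigma|$. We shall approximate $\Lambda$ to within $\eta/2$, uniformly, by a sum of $O_{k,\eta}(1)$ terms
\begin{equation}\label{term}
\alpha\,\id_C(x)\,\Lambda'(x,u-\Psi(x)).
\end{equation}
Here $\alpha\in[0,1]$, the cell $C$ and the nil-polynomial $\Psi$ have complexity $O_{k,\eta}(1)$, and $\Lambda'$ is a function of the same kind for $\Delta\setminus\{\sigma\}$. The induction hypothesis, applied to each $\Lambda'$ with a small enough error, then completes the proof.

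\medskip\noindent\textbf{Removing $f_\sigma$.} Apply Theorem~\ref{approxpoly} repeatedly. This partitions $\ZN$ into sets $Y_0,Y_1,\dots,Y_\ell$ with $\ell=O_{k,\eta}(1)$. On each $Y_i$ with $i\geq1$, the function $f_\sigma$ equals a nil-polynomial of degree at most $j-1$ and bounded complexity. Its restriction to $Y_0$ respects fewer than $(\eta/4)^{2^j}N^{j+1}$ cubes of dimension $j$.

Fix $x$, $u$ and the $t_i$ with $i\notin\sigma$. Let $T$ be the set of $(t_i)_{i\in\sigma}$ for which $x+t_\sigma\in Y_0$ and $\sum_\omega f_\omega(x+t_\omega)=u$. Take the alternating sum of this equation over a box in $T$. Every $\omega\neq\sigma$ omits an element of $\sigma$, so only $f_\sigma$ survives. Hence each box in $T$ gives a $j$-cube in $Y_0$ that $f_\sigma$ respects, and each cube arises from at most $N^{j-1}$ boxes. It follows that $T$ has density at most $\eta/4$. We may therefore discard the contribution of $x+t_\sigma\in Y_0$.

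For $i\geq1$, split the contribution of $x+t_\sigma\in Y_i$ according to the cells of Lemma~\ref{cells} that contain the points $x+t_\omega$ with $\omega\subseteq\sigma$. On each piece,
\[f_\sigma(x+t_\sigma)=\sum_{\omega\subsetneq\sigma}\Psi_\omega(x+t_\omega).\]
For $\omega\neq\emptyset$, absorb $\Psi_\omega$ into $f_\omega$ and the indicator functions into $w_\omega$. We obtain boundedly many terms $\id_C(x)\Lambda''(x,u-\Psi_\emptyset(x))$, where each $\Lambda''$ is a function of the original kind with $f_\sigma=0$.

\medskip\noindent\textbf{Removing $w_\sigma$.} Consider one such $\Lambda''$, and let $\eta'$ be small in terms of $\eta$ and the number of terms. Theorem~\ref{weakreg} gives $w'=H(r(\cdot)\Gamma)$, of degree at most $j-1$, with $\|w_\sigma-w'\|_{\mathsf{U}^j}\leq\eta'$.

For fixed $u$, the indicator of $\sum_{\omega\neq\sigma}f_\omega(x+t_\omega)=u$ is the average of
\[\overline{\chi(u)}\prod_{\omega\neq\sigma}\chi(f_\omega(x+t_\omega))\]
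over the characters $\chi$ of the discrete group generated by $u$ and the values of the $f_\omega$. So by~\eqref{box}, replacing $w_\sigma$ by $w'$ changes each value of $\Lambda''$ by at most $\eta'$.

Finally, split according to the cells of $r$ that contain the points $x+t_\omega$ with $\omega\subsetneq\sigma$. By Lemma~\ref{cells}\textbf{(ii)}, on each piece we may replace $w'(x+t_\sigma)$ by a constant $\alpha\in[0,1]$, with total error at most $\eta'$. The resulting terms have the form~\eqref{term}.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{main}]
Implied constants now depend on $k$ and $c$. If $\delta>1/2$, take $Q=\ZN$. Otherwise $N\geq D$ by~\eqref{Nlarge}, and Theorem~\ref{bsg} provides $W$, $u$ and $\phi\colon X\to\ZN$.

By Freiman's theorem in abelian groups~\cite{GreenRuzsa}, in the form of~\cite[Theorem~5.44]{TaoVu}, the set $W$ lies in a proper coset progression $P$ of rank $O(1)$ and size $O(|W|)$. If its subgroup is $\ZN$, then $\delta=\Omega(1)$ and we again take $Q=\ZN$. So we may assume that
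\[P=\Big\{b+\sum_{i\in[d]}n_iv_i:0\leq n_i<L_i\Big\}\]
is proper. Adding a generator with $L_i=1$ if necessary, we may also assume that the map $n\mapsto\sum_in_iv_i$ from $\mathbb{Z}^d$ to $\ZN$ is onto. Let $\mathcal{L}$ be its kernel.

\medskip\noindent\textbf{Passing to an exact equation.} Give $\mathbb{R}^d$ the Euclidean norm $(\sum_i(y_i/L_i)^2)^{1/2}$. As $P$ is proper, non-zero elements of $\mathcal{L}$ have norm at least $1$. So the closed Voronoi cell $\mathcal{F}$ of $\mathcal{L}$, which is convex and symmetric, contains the ball of radius $1/2$. Comparing volumes shows that $|\mathcal{L}\cap\varrho\mathcal{F}|\leq(\varrho+1)^d$ for all $\varrho>0$.

Lift each $\phi(z)$ to $\tilde\phi(z)\in\mathbb{Z}^d\cap\mathcal{F}$, and put
\[\psi(z)=\big(\lfloor\tilde\phi(z)_i/L_i\rfloor\big)_{i\in[d]}\in\mathbb{Z}^d.\]
Let $\tilde u\in\mathcal{F}$ be a lift of $u+b$. If $\partial\phi(x,t)\in u+W$, then for some $n\in\prod_i[0,L_i)$ we have
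\[\partial\tilde\phi(x,t)-\tilde u-n\in\mathcal{L}\cap(2^{k+1}+2\sqrt d)\mathcal{F}.\]
Thus $\partial\psi(x,t)$ takes only $O(1)$ values on such pairs. Conversely, fixing $\partial\psi(x,t)$ confines $\partial\tilde\phi(x,t)$ to a box with sides $2^{k+1}L_i$. It therefore confines $\partial\phi(x,t)$ to a set $B$ with $|B+W|=O(|P|)=O(\delta N)$.

Embed $\mathbb{Z}^d$ in $\mathbb{R}$ as a subgroup, so that $\psi$ becomes real-valued. By parts \textbf{(i)} and \textbf{(ii)} of Theorem~\ref{bsg}, there are $u'\in\mathbb{R}$ and $c_1=\Omega(1)$ such that $\Lambda(x)=\mathbb{P}_t(\partial\psi(x,t)=u')$ satisfies
\begin{equation}\label{twosides}
\ex_{x\in V}\Lambda(x)\geq c_1\qquad\text{and}\qquad\ex_{x\in\ZN}\Lambda(x)\leq\delta/c_1.
\end{equation}

\noindent\textbf{Finding the variety.} Apply Proposition~\ref{pointwise} to the family of all subsets of $[k+1]$, with $w_\omega=\id_X$, $f_\omega=(-1)^{|\omega|+1}\psi$ (extended by zero) and $\eta=c_1/8$. Put
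\[I(x)=\{i:x\in C_i,\ \Psi_i(x)=u'\}.\]
By~\eqref{twosides}, at least $c_1|V|/2$ points of $V$ have $\Lambda(x)\geq c_1/2$, and hence $\sum_{i\in I(x)}\alpha_i\geq3c_1/8$. There are $O(1)$ possibilities for $I(x)$, so $\Omega(|V|)$ of these points share the same set $I$. Let
\[Q=\{x:x\in C_i\text{ and }\Psi_i(x)=u'\text{ for all }i\in I\}.\]
Then $|Q\cap V|=\Omega(|V|)$. The $\alpha_i$ are non-negative, so every $x\in Q$ has $\Lambda(x)\geq c_1/4$. By~\eqref{twosides}, $|Q|\leq4|V|/c_1^2$.

On the product of the nilmanifolds involved, $C=\bigcap_{i\in I}C_i$ is a single cell. A generic real linear combination $\Psi$ of the functions $\Psi_i-u'$ with $i\in I$ vanishes on the finite set $\ZN$ exactly where all of them do. Thus $Q=\{x\in C:\Psi(x)=0\}$.

Finally, subdivide $C$ into $O(1)$ cells as in Lemma~\ref{cells}, and keep the one that contains the most points of $Q\cap V$. The nil-polynomial $\Psi$ respects every $(k+1)$-cube in this cell, which gives the last assertion of the theorem.
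\end{proof}

\end{document}
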